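\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\ba}{{\mathbf a}}
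\newcommand{\bc}{{\mathbf c}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\tR}{\widetilde R}
\newcommand{\tA}{\widetilde A}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Char}{char}

\title{A universal first order formula for every finitely generated subring of a finitely generated field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11U05; Secondary 12L12, 11E81, 11R52}
\keywords{Diophantine set, finitely generated field, Pfister form, Hilbert reciprocity, Cartier operator}

\begin{document}
\begin{abstract}
Every finitely generated subring $R$ of a finitely generated field $K$ has a Diophantine complement, and so is defined in $K$ by a universal formula. The dimension and the characteristic are arbitrary, and $R$ need not be integrally closed. When $R$ is the ring of integers of a number field $K$, this is a theorem of Park.
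\end{abstract}
\maketitle

\section{Introduction}

The negative solution of Hilbert's tenth problem rests on the theorem of Davis, Putnam, Robinson and Matiyasevich (DPRM) that the listable subsets of $\Z^m$ are Diophantine. It is much harder to recognize Diophantine sets over a field $K$. Here a subset of $K^m$ is \textit{Diophantine} if an existential formula in the language of rings, with parameters from $K$, defines it. A set is \textit{universally definable} if its complement is Diophantine.

After work of Robinson \cite{Rob49} and Poonen \cite{Poo09}, Koenigsmann \cite{Koe16} proved that $\Z$ is universally definable in $\Q$. Park \cite{Par13} proved the same for the ring of integers of any number field. Eisentr\"ager and Morrison \cite{EM18} treated global function fields of odd characteristic, and Daans \cite{Daa21} showed that any finitely generated subring of a global field is universally definable in its fraction field. Later papers reduced the number of quantifiers; see for instance \cite{Daa24, Sun26}. Very recently, Bhargava and Burungale \cite{BB26} showed that over a number field all listable sets are Diophantine. For global function fields, see \cite{PV26}.

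All of these results concern rings of dimension one. They suggest the following question.

\begin{question}
Is every finitely generated domain universally definable in its fraction field?
\end{question}

The closest result beyond global fields is due to Daans and Dittmann \cite{DD26}. They universally define the rings of $S$-integers in one-variable function fields over a global or nonarchimedean local field, such as $\Q[x]$ in $\Q(x)$. We answer the question affirmatively, and we allow the field to be larger than the fraction field.

\begin{thm}\label{T:main}
Let $K$ be a finitely generated field, and let $R \subseteq K$ be a finitely generated subring. Then $K - R$ is Diophantine in $K$. That is, for some polynomial $g$ over $K$,
$$R = \{t \in K \mid \forall y_1, \dots, y_m \in K,\ g(t, y_1, \dots, y_m) \neq 0\}.$$
\end{thm}

Three difficulties appear in higher dimension. The first is to define valuation rings existentially. The definitions of valuations in \cite{BDD23, DP23} use local-global principles for Pfister forms. In high dimension, the cohomological principles behind \cite{DP23} depend on resolution of singularities when the characteristic is $2$. We use no local-global principle beyond the one for quaternion algebras over global fields. Instead, we represent polynomials by a Pfister form using Hensel's lemma, and we descend with a norm principle. This works in every residue characteristic.

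The second difficulty is to handle infinitely many prime divisors with one formula. We specialize at variable points, and apply in the residue fields the reciprocity argument of Koenigsmann and Park, in the form given to it by Daans \cite{Daa21}.

The third difficulty is that $R$ need not be an intersection of valuation rings. Two examples are $\Z[x^2] + 4\Z[x]$ and $\{f \in \Z[x,y] \mid f(x,0) \equiv f(x,1) \bmod 2\}$. To exclude an element from such a ring, one may have to compare its expansions at different valuations, modulo a power of $p$. We do this with constant-term functionals, which extend a device of Pheidas \cite{Phe91}. We keep the functionals at the different valuations in step by means of an elliptic curve, as in the method of Denef \cite{Den78}.

Sections 2, 3 and 4 treat these three points in turn, and Section 5 completes the proof. We use \cite{BB26} only when $K$ itself is a number field.

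\section{An Existential Definition of Valuation Rings}

For a valuation $w$ of any rank, $\cO_w$, $\mm_w$ and $\kappa_w$ denote its ring, maximal ideal and residue field. For a finite place $v$ of a global field $k$, the ring $\cO_v$ lies in $k$, and $k_v$ is the completion. For definable sets $X$ and $Y$, we write $X+Y$, $XY$ and $X/Y$ for the sets of sums, products and quotients. We use three standard facts about finitely generated fields.
\begin{itemize}
\item[(D1)] If $K'/K$ is finite and $D$ is Diophantine in $K'$, then $D \cap K^m$ is Diophantine in $K$. So we may pass to finite extensions.
\item[(D2)] If $K/K'$ is finite and purely inseparable, then $K'$ is Diophantine in $K$, since it is a finite-dimensional space over some $K^{p^s}$. Hence so are the Diophantine subsets of $K'$.
\item[(D3)] If $\cO_w$ and $\mm_w$ are Diophantine, then so is the preimage of any Diophantine set over $\kappa_w$.
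\end{itemize}

\begin{notation}
Let $N_b(X,Y) = X^2 + XY + bY^2$. This is the norm of $X + Y\beta$, where $\beta^2 - \beta + b = 0$.
\begin{itemize}
\item A \textit{frame} in a field $L$ is a triple $\ff = (b,\pi,e) \in L^3$ with $(1-4b)\pi \neq 0$. We write $H_{b,\pi}$ for the cyclic quaternion algebra $(L[\beta],\pi)$, whose norm form is $\langle 1,-\pi\rangle \otimes N_b$.
\item A valuation $w$ on $L$ is \textit{adapted} to $\ff$ if $w(b) \geq 0$, the form $N_b$ is anisotropic over $\kappa_w$, the value $w(\pi)$ is positive and not divisible by $2$, and $w(e)>0$. Then $w(N_b(r,s)) = 2\min(w(r),w(s))$.
\item Over a global field, $\Delta_{b,\pi}$ is the set of places where $H_{b,\pi}$ ramifies. The frame \textit{isolates} a finite place $v$ if $v$ is adapted to it, $v(\pi) = v(e) = 1$, and every other $u \in \Delta_{b,\pi}$ is finite with $u(1-e) = 1$.
\item $\cJ_\ff(L) := \{2y_1 + y_2 \mid N_b(y_1,y_2) - \pi N_b(y_3,y_4) = e(1-e),\ y_i \in L\}$.
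\item $\cM_\ff(L) := \cJ_\ff(L)/(1 - e + \cJ_\ff(L))$.
\end{itemize}
By weak approximation, every finite place is isolated by some frame.
\end{notation}

\begin{lemma}\label{L:M}
\hfill
\begin{itemize}
\item[(a)] If $w$ is adapted to $\ff$, then $\cM_\ff(L) \subseteq \mm_w$.
\item[(b)] If $\ff$ isolates the place $v$ of a global field $k$, then $\cM_\ff(k) = \mm_v$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The terms $N_b(y_1,y_2)$ and $\pi N_b(y_3,y_4)$ cannot have the same finite value, so both lie in $\mm_w$. Hence $\cJ_\ff(L) \subseteq \mm_w$, and (a) follows.

(b) Suppose that $u(z)>0$ for all $u \in \Delta_{b,\pi}$. Then $X^2 - zX + e(1-e)$ is Eisenstein at these places. The field it defines therefore splits $H_{b,\pi}$ and embeds in it, so $z \in \cJ_\ff(k)$. Now let $z \in \mm_v$ be arbitrary. Choose $d$ close to $1$ at $v$ and close to $0$ at the rest of $\Delta_{b,\pi}$. Then $zd$ and $d-1+e$ lie in $\cJ_\ff(k)$, so $z \in \cM_\ff(k)$.
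\end{proof}

Let $n \geq 1$ and $\bx = (x_1,\dots,x_n) \in (L^\times)^n$. Put $\nu_i = N_b(x_i,1)$ and $\nu = \nu_1 \cdots \nu_n$, and consider the Pfister form
$$\phi = \langle 1,x_2\rangle \otimes \dots \otimes \langle 1,x_n \rangle \otimes N_b.$$
Let $\cP_{\ff,\bx}(L)$ be the set of $z \in L$ for which there are $\mu \in \cM_\ff(L)$, vectors $\by, \by'$ over $L$, and $r_i,s_i \in L$ with $N_b(r_i,s_i) = 1$, such that
\begin{equation}\label{E:P}
\phi(\by) - \pi(1+\mu)\phi(\by') = \prod_{i=2}^n (r_i^2 + x_is_i^2) + \frac{\pi x_1z^2}{\nu_1}.
\end{equation}

\begin{prop}\label{P:P}
\hfill
\begin{itemize}
\item[(a)] Let $w$ be adapted to $\ff$, with $w(x_i) \geq 0$ for all $i$. Suppose either that $w(\pi), w(x_1), \dots, w(x_n)$ are independent modulo twice the value group, or that the reduction of $\langle 1,x_1\rangle \otimes \phi$ is anisotropic over $\kappa_w$. Then $w(\pi x_1z^2) \geq 0$ for all $z \in \cP_{\ff,\bx}(L)$.
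\item[(b)] Let $\ff$ isolate the place $v$ of a global field $k$, and let $\bx$ be algebraically independent over $k$. Let $V_d \subseteq \cO_v[\bx]$ consist of the polynomials of degree at most $d$ in each variable. Then $\cP_{\ff,\bx}(k(\bx))$ contains the ring $\cA := \bigcup_m \nu^{-m}V_{2m}$.
\end{itemize}
\end{prop}
\begin{proof}
(a) We have $w(\nu_1) = 0$ and $z^2/\nu_1 = N_b(x_1z/\nu_1, z/\nu_1)$. Move the last term of \eqref{E:P} to the left. The left side becomes a sum of terms $(-\pi)^{\epsilon_0}x_1^{\epsilon_1}\cdots x_n^{\epsilon_n}N_b(\cdot,\cdot)$ with distinct $\epsilon \in \{0,1\}^{n+1}$, some of them multiplied by $1+\mu \in 1+\mm_w$. Under either hypothesis, the value of such a sum is the least value of its terms. The remaining product lies in $\cO_w$, because the $r_i$ and $s_i$ do.

(b) Let $z \in \cA$. Choose $m$ such that $z \in \nu^{-(m-1)}V_{2m-2}$ and $\beta^{2m} \equiv 1 \pmod \pi$. Write
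$$(X+\beta)^{2m} = p_0(X) + p_1(X)\beta, \qquad p_0,p_1 \in \cO_v[X].$$
Then $p_0$ is monic of degree $2m$, and $\deg p_1 < 2m$. Let $\beta'$ be the conjugate of $\beta$. A common root of $p_0$ and $p_1$ modulo $\pi$ would equal both $-\beta$ and $-\beta'$, which is impossible. Since $p_0(0) \equiv 1$, the polynomials $p_0$ and $Xp_1$ are coprime modulo $\pi$.

Take $r_i = p_0(x_i)/\nu_i^m$ and $s_i = p_1(x_i)/\nu_i^m$, and let $g$ be the right side of \eqref{E:P}. Let $Y_i$ be the module of pairs $(a,a') \in \cO_v[x_i]^2$ of degree at most $2m$, where for $i \geq 2$ we also require $\deg a' < 2m$. Then $\phi$ gives a quadratic map $Y_1 \otimes \dots \otimes Y_n \to V_{4m}$. At the point $\by_0 = \bigotimes_i (p_0(x_i),p_1(x_i))$ we have
$$\phi(\by_0) = \nu_1^{2m}\prod_{i \geq 2}\bigl(p_0(x_i)^2 + x_ip_1(x_i)^2\bigr) \equiv \nu^{2m}g \pmod{\pi V_{4m}}.$$
In particular $g \neq 0$. The differential at $\by_0$ is the tensor product of the maps
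\begin{align*}
(a,a') &\mapsto (x_1+\beta')^{2m}(a+a'\beta) + (x_1+\beta)^{2m}(a+a'\beta') && \text{on } Y_1,\\
(a,a') &\mapsto p_0(x_i)a + x_ip_1(x_i)a' && \text{on } Y_i,\ i \geq 2.
\end{align*}
By coprimality, each of these maps onto the polynomials of degree at most $4m$ modulo $\pi$. So Hensel's lemma solves $\phi(\by) = \nu^{2m}g$ over the henselization of $\cO_v$. Thus $\phi$ represents $g$ over $k'(\bx)$, for some finite separable extension $k' \subseteq k_v$ of $k$.

By weak approximation in $k'$, some $c \in k'$ has norm $\pi(1+\mu)$ with $\mu \in \mm_v$. The Pfister form $\rho = \langle 1,-g\rangle \otimes \phi$ is hyperbolic over $k'(\bx)$, so $c$ is a similarity factor of $\rho$ there. Scharlau's norm principle, which holds in every characteristic, says that the norm of a similarity factor is a similarity factor \cite[\S 20]{EKM08}. So $\langle 1,-\pi(1+\mu)\rangle \otimes \rho$ is hyperbolic over $k(\bx)$. Hence $g$ is a similarity factor of $\langle 1,-\pi(1+\mu)\rangle \otimes \phi$, and therefore a value of it. This is \eqref{E:P}.
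\end{proof}

Next we allow denominators. A $\Z$-valued valuation $w$ is \textit{adapted to $(\ff,\bx)$} if it is adapted to $\ff$, the $x_i$ lie in $\cO_w$, and the following holds. There is a finite field $\kappa \subseteq \kappa_w$ containing $\bar b$ such that, for each $\ba \in \{0,1\}^n$, there is a $\kappa$-embedding
$$\kappa_w \to \kappa((t_1))\cdots((t_n)), \qquad \bar x_i \mapsto a_i + t_i.$$
The \textit{Gauss ring} of $v$ in $k(\bx)$ is the localization of $\cO_v[\bx]$ at $\mm_v[\bx]$.

\begin{prop}\label{P:G}
For each $n$, one existential formula with parameters $\ff,\bx$ defines sets $\cG_{\ff,\bx}(L)$ with the following properties.
\begin{itemize}
\item[(a)] If $w$ is adapted to $(\ff,\bx)$, then $\cG_{\ff,\bx}(L) \subseteq \mm_w$.
\item[(b)] In the situation of Proposition \ref{P:P}(b), $\cG_{\ff,\bx}(k(\bx))$ contains the maximal ideal of the Gauss ring of $v$.
\end{itemize}
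\end{prop}
\begin{proof}
Let $\cP' = \{z \mid z^{2^{n+1}} \in \cP_{\ff,\bx}\}$. For $\ba \in \{0,1\}^n$ put
$$\phi_\ba = \bigotimes_{i=1}^n \langle 1, l_{a_i}(x_i)\rangle \otimes N_b, \quad\text{where}\quad l_0 = \frac{X}{N_b(X,1)}, \quad l_1 = \frac{(X-1)(X^3-X+1)}{N_b(X,1)^2}.$$
Given $s$ and vectors $\by_{j,\ba}$ for $1 \leq j \leq n$, let $\Sigma_j$ be the list consisting of $\pi$, $s$, and the coordinates of all $\by_{i,\ba}$ with $i \leq j$. Let $\cU$ be the set of $s$ for which the vectors can be chosen so that
\begin{itemize}
\item each $\phi_\ba(\by_{j,\ba})$ is a linear combination of $\Sigma_{j-1}$ with coefficients in $\cP'$, and
\item $1$ is a linear combination of $\Sigma_n$ with coefficients in $\cP'$.
\end{itemize}
Put $\cG_{\ff,\bx} = \pi\cP'/\cU$.

(a) The embedding attached to $\ba$ sends $l_{a_i}(\bar x_i)$ to $t_i$ times a unit of $\kappa[[t_i]]$. So $\phi_\ba$ is anisotropic over $\kappa_w$, and likewise $\langle 1,x_1\rangle \otimes \phi$. By Proposition \ref{P:P}(a), the elements of $\cP'$ have value at least $-\varepsilon$, where $\varepsilon = w(\pi)/2^{n+2}$. Let $m_j$ be the least value on $\Sigma_j$. Then $m_n \leq \varepsilon$. Every coordinate of $\by_{j,\ba}$ has value at least $(m_{j-1}-\varepsilon)/2$, so $m_{j-1} \leq \max(m_j, 2m_j+\varepsilon)$. Thus $m_0 \leq (2^{n+1}-1)\varepsilon < w(\pi)$, which forces $w(s) = m_0$. Every element of $\cG_{\ff,\bx}$ therefore has value at least $w(\pi)/2$.

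(b) The ring $\cA$ is the coordinate ring of $(\mathbb P^1_{\cO_v} - \{N_b = 0\})^n$, and $\cA_{(\pi)}$ is the Gauss ring. Since $\cA \subseteq \cP'$, it suffices to show that each $s \in \cA - \pi\cA$ lies in $\cU$. Note that $\dim \cA/(\pi,s) \leq n-1$.

Let $I \ni \pi$ be a proper ideal with $\dim \cA/I \leq n-1$, and let $\pp$ be a minimal prime of $I$. The functions $l_0$ and $l_1$ have no common zero, so some $\phi_\ba$ is nonsingular at $\pp$. It has $2^{n+1}$ variables, and the residue field at $\pp$ is a $C_n$ field. So it has a nontrivial zero there, which lifts to the Artinian ring $(\cA/I)_\pp$. The product of these Artinian rings is a localization of $\cA/I$. Clearing denominators, we find vectors $\by_\ba$ over $\cA$ with $\phi_\ba(\by_\ba) \in I$, such that no minimal prime of $I$ contains all their coordinates. Adding these coordinates to $I$ lowers $\dim \cA/I$. Starting from $(\pi,s)$, we reach the unit ideal in at most $n$ steps.
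\end{proof}

A \textit{prime divisor} of a finitely generated field $K$ is the valuation given by a height one prime of a normal finitely generated domain with fraction field $K$.

\begin{thm}\label{T:val}
Let $w$ be a prime divisor of a finitely generated field $K$, with $\Char \kappa_w = p > 0$. Then $\cO_w$ and $\mm_w$ are Diophantine in $K$.
\end{thm}
\begin{proof}
It suffices to treat $\mm_w$. Let $n$ be the transcendence degree of $\kappa_w$. If $n=0$, use Lemma \ref{L:M}. Otherwise, we first arrange that $K$ contains a global field $k$ such that $w$ has ramification index $1$ over a place $v$ of $k$. In characteristic $p$, let $k$ be generated by a uniformizer. In characteristic $0$, Epp's theorem (\cite{Epp73}, \cite[Tag 09F9]{Stacks}) says that this holds after a finite extension of the constants. The theorem applies because the largest perfect subfield of $\kappa_w$ is finite.

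After adjoining roots of unity of order prime to $p$ to $k$ and $K$, we may also assume that $\kappa_w$ is the function field of a smooth affine $\kappa_v$-variety with $2^n$ distinct rational points. Index these points by $\{0,1\}^n$. Choose $x_1,\dots,x_n \in \cO_w$ such that the $\bar x_i - a_i$ are regular parameters at the point $\ba$. Let $\ff$ isolate $v$. Then $w$ is adapted to $(\ff,\bx)$, it extends the Gauss valuation, and $K/k(\bx)$ is finite.

Let $\cO'$ be the integral closure of the Gauss ring in $K$, with module generators $\theta_1,\dots,\theta_d$. Choose $x_1' \in \cO'$ congruent to $x_1$ at $w$ and lying in all the other maximal ideals. Then $\cO_w = \cO'[1/x_1']$, and $w$ is also adapted to $(\ff,\bx')$, where $\bx' = (x_1',x_2,\dots,x_n)$. By Proposition \ref{P:G},
$$\mm_w = \pi^{-1}\cG_{\ff,\bx'}(K) \cdot \sum_i \cG_{\ff,\bx}(K)\,\theta_i. \qedhere$$
\end{proof}

\section{Consequences of Hilbert Reciprocity}

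\subsection{Background: Frobenius powers and constants}

The letter $Q$ always denotes a power of $p$, possibly $1$.

\begin{lemma}\label{L:frob}
Let $L$ be finitely generated of characteristic $p$, and let $t \in L$ be transcendental over $\F_p$. Then the set of triples $(t^Q,y,y^Q)$, with $y \in L$, is Diophantine.
\end{lemma}
\begin{proof}
Eisentr\"ager and Shlapentokh \cite[\S 5]{ES17} proved that the set of pairs $(y,y^Q)$ is Diophantine. Given $t^Q$ and $y' = y^{Q'} \neq 0$, require that $t^Qy' = (ty)^{Q_1}$ and $(t^Q+1)y' = ((t+1)y)^{Q_2}$ for some $Q_1,Q_2$. If $Q_1 = Q$ or $Q_2 = Q$, then $y' = y^Q$. Otherwise the cyclic group generated by $y$ contains nontrivial powers of both $t$ and $t+1$, which is impossible.
\end{proof}

\begin{notation}\label{N:setup}
Let $K = k(\bx,\theta)$, where $\bx = (x_1,\dots,x_n)$ is a transcendence basis over $k$ and $n \geq 1$. The minimal polynomial $F(\bx,X)$ of $\theta$ is separable of degree $d$ and lies in $k[\bx][X]$. We are in one of two cases.
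\begin{itemize}
\item $\Char K = 0$. Then $k$ is the field of constants of $K$, assumed totally imaginary, and $v$ is a finite place of $k$.
\item $\Char K = p$. Then $k = \F_q(x_0)$, where $\F_q$ is the field of constants, $F$ has coefficients in $\F_q[x_0]$, and $v$ is the $x_0$-adic place.
\end{itemize}
Fix a frame $\ff = (b,\pi,e)$ isolating $v$. In both cases, extending the constants does not change $F$.
\end{notation}

In characteristic $p$, let $C \subseteq k$ be the Diophantine set of all $x_0^Q$ and all $x_0^Q + x_0^{Q'}$. In characteristic $0$, let $C$ be given by the next lemma, whose idea goes back to \cite{Den78, KR95}.

\begin{lemma}
If $\Char K = 0$, there is a set $C \subseteq k$, Diophantine in $K$, which is dense in $\prod_{u \in S}k_u$ for every finite set $S$ of finite places.
\end{lemma}
\begin{proof}
For odd $a \in \Z$, the point $U = (0,1)$ on $E\colon Y^2 = X^3+aX+1$ has infinite order, since $X(2U) = a^2/4$. Infinitely many primes occur in the denominators of the $j$-invariants of these curves, so they lie in infinitely many geometric isogeny classes. Choose $E$ that is not a quotient of the Albanese variety of $K/k$. Then $E(K) = E(k)$.

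Put $\zeta = -X/Y$, and let $C_0$ be the set of quotients of values of $\zeta$ on $E(K)$. For nonzero integers $i,j$, the quotient $\zeta(i\,m!\,U)/\zeta(j\,m!\,U)$ tends to $i/j$ at every prime as $m \to \infty$. Take $C = \sum \alpha_iC_0$, where $(\alpha_i)$ is a basis of $k/\Q$.
\end{proof}

\subsection{Specializing at a point}

A \textit{point} above $\bc \in k^n$ is a pair $\xi = (\bc,\vartheta)$, where $\vartheta \in k_v$ is a simple root of $F(\bc,X)$. Put $L_\xi = k(\vartheta) \subseteq k_v$ and $t_i = x_i-c_i$. Expansion at $\xi$ gives an embedding
$$\iota_\xi \colon K \to L_\xi((t_1))\cdots((t_n)).$$
It induces a valuation $w_\xi$ on $K$, with residue field $L_\xi$ and least positive value $w_\xi(t_1)$. We write $f(\xi)$ for the residue of $f \in \cO_{w_\xi}$. The local ring $(\cO_\xi,\mm_\xi)$ of $k[\bx,\theta]$ at $\xi$ is regular, and $\cO_{w_\xi}$ dominates it.

Suppose that $F$ has coefficients in $\cO_v$, and that $0$ is a simple root of $F(0,X)$ modulo $\mm_v$. Then above each $\bc$ with coordinates in $\mm_v$ there is a unique point with $v(\vartheta)>0$. We call it the \textit{marked point} above $\bc$.

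\begin{lemma}\label{L:spec}
\hfill
\begin{itemize}
\item[(a)] There is a Diophantine family of sets $\cB_\bc$ such that $k[\bx]_{(\bt)} \subseteq \cB_\bc \subseteq \cO_{w_\xi}$ for every point $\xi$ above $\bc$. Also, each $f \in \cM_\ff(K)$ lies in $\cO_{w_\xi}$ and satisfies $v(f(\xi))>0$.
\item[(b)] There are Diophantine families $\cO'_\bc$ and $\mm'_\bc$ such that, for the marked point $\xi$ above $\bc$,
$$\cO_\xi \subseteq \cO'_\bc \subseteq \cO_{w_\xi}, \qquad \mm_\xi \subseteq \mm'_\bc \subseteq \mm_{w_\xi}.$$
Such Diophantine sets also exist for any one fixed point with $\vartheta \in k$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $w$ be the composite of $w_\xi$ with the valuation of $L_\xi \subseteq k_v$. It is adapted to $\ff$, which gives the statement on $\cM_\ff(K)$. Its value group has basis $w(\pi),w(t_1),\dots,w(t_n)$. Put $\cP = \cP_{\ff,\bt}(K)$. For $z \in \cP$, Proposition \ref{P:P}(a) gives $w_\xi(t_1z^2) \geq 0$, so $w_\xi(z) \geq 0$. Hence
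$$\cB_\bc := \cP\Big/\Bigl((C-\{0\}) + \sum_i t_i\cP\Bigr) \subseteq \cO_{w_\xi}.$$
Let $g,s \in k[\bt]$, where $s$ has nonzero constant term, and put $\nu = \prod N_b(t_i,1)$. Take $m$ large, and scale $g$ and $s$ so that $s = \nu^m + \sum t_ih_i$. Here $g$ and the $h_i$ have degree at most $2m$ in each variable. If $\gamma \in C-\{0\}$ has large valuation at $v$, then $\gamma g/\nu^m$ and the $\gamma h_i/\nu^m$ lie in $\cP$ by Proposition \ref{P:P}(b). So $g/s \in \cB_\bc$.

(b) Let $B = k[\bx]_{(\bt)}[\theta]$ and $\cB' = \sum_{i<d}\cB_\bc\theta^i$, so that $B \subseteq \cB' \subseteq \cO_{w_\xi}$. Let $H \in \cO_v[X]$ be the quotient of $F(\bc,X)$ by the minimal polynomial of $\vartheta$. If $g \in B$ vanishes at $\xi$, then $H(\theta)g \in \sum t_iB$. Since $H(0)$ is a unit at $v$, the element $H(\theta)/H(0)$ lies in
$$\cU' = 1 + \sum_{0<i<d}\pi^{-1}\cM_\ff(K)\theta^i.$$
This set consists of $w$-units, because $w(\theta)>0$ and $w(\pi)$ is the least positive value. Put $\cJ = (\sum t_i\cB')/\cU'$. Then $B \cap \mm_\xi \subseteq \cJ \subseteq \mm_{w_\xi}$. We take $\cO'_\bc = \cB'/(1+\cJ)$ and $\mm'_\bc = \cJ/(1+\cJ)$. For one fixed point, use $\cU' = \{H(\theta)\}$ instead.
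\end{proof}

Let $\Phi$ be an existential formula with parameters in $k$, written as a system of polynomial equations. Let its quantifiers range over $\cO'_\bc$, and replace each equation $g=0$ by $g \in \mm'_\bc$. We call the result the \textit{transfer} of $\Phi$. It is existential over $K$, uniformly in $\bc$. It holds for $f_1,\dots,f_m \in \cO_\xi$ if and only if $\Phi(f_1(\xi),\dots,f_m(\xi))$ holds in $L_\xi$.

\subsection{Prescribing ramification}

Fix $\omega \in k$ whose only zero is $v$; in characteristic $p$ take $\omega = x_0$. The next lemma is the argument of \cite{Daa21}, made uniform in the marked point.

\begin{lemma}\label{L:recip}
Let $\xi$ be a marked point and $L = L_\xi$. There are existential formulas, depending on $\xi$ only through the parameter $\vartheta$, which define a set $\Psi \subseteq L^2$ and sets $\cO_{b',\pi'} \subseteq L$ with the following properties.
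\begin{itemize}
\item[(a)] For each $(b',\pi') \in \Psi$ there is a finite place $u$ of $L$ such that $u(b') \geq 0$, the form $N_{b'}$ is anisotropic over $\kappa_u$, the value $u(\pi')$ is positive and odd, and $\cO_{b',\pi'} \subseteq \cO_u$.
\item[(b)] Every finite place $u$ with $u(\omega)=0$ and $u(\vartheta) \geq 0$ arises in this way from a pair with $u(\pi') = 1$ and $\cO_{b',\pi'} = \cO_u$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $u_0$ be the place given by $L \subseteq k_v$. It is the only place above $v$ at which $\vartheta$ has positive value, and $\cO_{u_0}$ is the localization of $\cO_v[\vartheta]$ at $(\pi,\vartheta)$. So by Lemma \ref{L:M},
$$\mm_{u_0} = \cJ_0/(1+\cJ_0), \qquad\text{where } \cJ_0 = \cM_\ff(L) + \sum_{0<i<d}\pi^{-1}\cM_\ff(L)\vartheta^i.$$
Let $T$ be the set of sums of two reduced traces of norm one elements of $H_{b',\pi'}$. Since $L$ has no real places, $T = \bigcap_{u \in \Delta_{b',\pi'}}\cO_u$. This is \cite[Proposition 2.3]{Par13} for number fields, following \cite{Poo09}; for all global fields see \cite[\S 2]{Dit18}. Define $\Psi$ by
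$$b'-b,\ \pi'/\pi-1 \in \mm_{u_0}, \qquad b',\ (1-4b')^{-1},\ \pi',\ \vartheta^{v(\omega)}/\omega \in T,$$
and put $\cO_{b',\pi'} = T/(\omega+\pi'T)$.

(a) The first conditions give $u_0 \in \Delta_{b',\pi'}$. By Hilbert reciprocity there is a second ramified place $u$. The polynomial $X^2-X+b'$ has separable reduction at $u$. So this reduction is irreducible, and $u(\pi')$ is odd, hence positive. If $u$ lay above $v$, the last condition would give $u(\vartheta)>0$ and $u=u_0$. Thus $u(\omega) \leq 0$, and $\cO_{b',\pi'} \subseteq \cO_u$.

(b) Choose $b'$ congruent to $b$ at $u_0$, with $X^2-X+b'$ irreducible over $\kappa_u$. The quadratic field it defines splits the quaternion algebra ramified exactly at $u$ and $u_0$. So this algebra is $H_{b',\pi'}$ for some $\pi'$ of odd value at both places. Multiplying $\pi'$ by a norm, we arrange that $u(\pi')=1$ and $\pi'/\pi \in 1+\mm_{u_0}$. Then $T = \cO_u \cap \cO_{u_0}$ and $(b',\pi') \in \Psi$. The set $\omega+\pi'T$ consists of $u$-units and comes arbitrarily close to $0$ at $u_0$. Hence $\cO_{b',\pi'} = \cO_u$.
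\end{proof}

\subsection{Imposing integrality at each prime divisor}

In characteristic $0$, let $\alpha = 1/M$ for a positive integer $M$. In characteristic $p$, let $\alpha = x_0$. Let $\tA$ be the integral closure in $K$ of the ring generated by $\alpha,x_1,\dots,x_n$.

\begin{prop}\label{P:poles}
\hfill
\begin{itemize}
\item[(a)] Some Diophantine set disjoint from $\tA$ contains every $f \in K$ that is not integral over $k[\bx]$.
\item[(b)] If $\Char K = 0$ and $M$ is sufficiently divisible, then $K-\tA$ is Diophantine.
\end{itemize}
\end{prop}
\begin{proof}
We may extend the constants, and translate the variables by integers or by elements of $\F_q$. In characteristic $0$, we may thus assume that $F(\ba,X)$ has $d$ distinct roots in $k$ for all $\ba \in \{0,1\}^n$. Let $\rho_1,\dots,\rho_d$ be the roots for $\ba=0$, and choose $v$ so that $F$ is $v$-integral and the $\rho_j$ are distinct modulo $\mm_v$. In characteristic $p$, we may assume that $F(0,X)$ has $d$ distinct roots $\rho_j \in \F_q$ modulo $x_0$.

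Above each $\bc$ with coordinates in $\mm_v$ there are now $d$ points $\xi_1,\dots,\xi_d$. The point $\xi_j$ is the marked point for the generator $\theta-\rho_j$. The set $C_v := C \cap \mm_v = C \cap \cM_\ff(K)$ is infinite and Diophantine.

(a) Take the set of $f$ such that, for some $\bc \in C_v^n$ and some $j$, the transfer at $\xi_j$ of the following formula holds:
$$\exists (b',\pi') \in \Psi \colon \quad \alpha,\ c_1,\dots,c_n,\ 1/(\pi'f) \in \cO_{b',\pi'}.$$
If $f \in \tA$, then $f \in \cO_{\xi_j}$, and $f(\xi_j)$ is integral over the ring generated by $\alpha$ and $\bc$. So the formula fails, by Lemma \ref{L:recip}(a).

Suppose that $f$ is not integral over $k[\bx]$. Then some coefficient $\delta \in k(\bx)$ of its characteristic polynomial is not a polynomial. Choose a nonzero $g \in k[\bx]$ with $gf \in k[\bx,\theta]$. Call a finite place of $k$ \textit{good} if $\omega$ is a unit there, and $\alpha$, the $\rho_j$ and the coefficients of $F$ are integral there. It suffices to find $\bc \in C_v^n$ with $g(\bc) \neq 0$, and a good place at which $\bc$ is integral and $\delta(\bc)$ is not. Indeed, $\pm\delta(\bc)$ is an elementary symmetric function of the $f(\xi_j)$. So some $f(\xi_j)$ then has a pole above that place, and Lemma \ref{L:recip}(b) applies.

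Say that $x_1$ occurs in the reduced denominator of $\delta$. Choose $c_2,\dots,c_n \in C_v$ such that $g(X,c_2,\dots,c_n) \neq 0$ and $\delta_1(X) = \delta(X,c_2,\dots,c_n)$ is not a polynomial.

In characteristic $0$, there are infinitely many places $u$ for which $\delta_1$ has a pole at an integer of $k_u$. Take a good one at which $c_2,\dots,c_n$ are integral, and take $c_1 \in C_v$ close to the pole.

In characteristic $p$, all places other than $0$ and $\infty$ are good. Write $\delta_1 = \delta_2+\delta_3$, where $\delta_2$ is a polynomial and $\delta_3 \neq 0$ vanishes at $X=\infty$. Fix $Q'$ such that $x_0^{Q'}$ is not a pole of $\delta_3$, put $c_1 = x_0^{Q'}+x_0^Q$, and let $Q \to \infty$. The valuation of $\delta_3(c_1) \neq 0$ tends to infinity at $\infty$ and is bounded below at $0$. By the product formula, the total degree of its poles at good places is unbounded. For $\delta_2(c_1)$ this degree is bounded, so any large $Q$ works.

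(b) Choose $M$ such that every $u \nmid M$ is good, $F$ is irreducible modulo $u$, and each $F(\ba,X)$ has distinct roots modulo $u$. This is possible because $F$ is absolutely irreducible. For such $u$, the Gauss valuation has a unique extension $w_u$ to $K$. It is unramified, and $1,\theta,\dots,\theta^{d-1}$ is a basis of $\cO_{w_u}$ over the Gauss ring. If $u$ is adapted to a frame $\ff_1$ in $k$, then $w_u$ is adapted to $(\ff_1,\bx)$.

Apply Lemma \ref{L:recip} at a point above $\bc = 0$, where $L=k$. Let $\mathcal F$ be the set of frames $(b_1,\pi_1,e_1) \in C^3$ for which some $(b',\pi') \in \Psi$ satisfies
$$1/M \in \cO_{b',\pi'}, \qquad b_1-b',\ \pi_1/\pi'-1,\ e_1 \in \pi'\cO_{b',\pi'}.$$
By transfer, $\mathcal F$ is Diophantine in $K$. Every frame in $\mathcal F$ has an adapted place $u \nmid M$. Conversely, every $u \nmid M$ is isolated by a frame in $\mathcal F$. To see this, take $(b',\pi')$ from Lemma \ref{L:recip}(b), approximate it at $u$ by $b_1,\pi_1 \in C$, and then choose $e_1$ using the density of $C$ at $\Delta_{b_1,\pi_1}$. By Proposition \ref{P:G},
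$$\bigcup_{u \nmid M}\mm_{w_u} = \bigcup_{\ff_1 \in \mathcal F}\ \sum_{i<d}\cG_{\ff_1,\bx}(K)\theta^i,$$
and this set is Diophantine. An element $f$ integral over $k[\bx]$ lies outside $\tA$ exactly when $1/f$ lies in this set. Now use (a).
\end{proof}

\begin{cor}\label{C:normal}
Let $R$ be a finitely generated domain, and let $\tR$ be its integral closure in a finite extension $K$ of $\Frac R$. Then $K-\tR$ is Diophantine.
\end{cor}
\begin{proof}
This is trivial for finite $K$, and for global $K$ it is proved in \cite{Daa21}. So assume that $\dim R \geq 2$.

In characteristic $0$, adjoin $\sqrt{-1}$ to $K$. By Noether normalization, $R[1/M]$ is finite over a polynomial ring $\Z[1/M][\bx]$ for all sufficiently divisible $M$. So $K-\tR[1/M]$ is Diophantine for such $M$. The ring $\tR$ is the intersection of $\tR[1/M]$ with finitely many rings $\cO_w$, where $w$ is a prime divisor and $w(M)>0$. These have Diophantine complements by Theorem \ref{T:val}.

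In characteristic $p$, the ring $R$ is finite over a polynomial ring $\F_p[x_0,\dots,x_n]$. An element is integral if and only if its $p^s$-th power is. So by (D2) we may assume that $K$ is separable over $\F_p(x_0,\dots,x_n)$. An element lies in $\tR$ if and only if it is integral over both $\F_p(x_0)[x_1,x_2,\dots,x_n]$ and $\F_p(x_1)[x_0,x_2,\dots,x_n]$. Apply Proposition \ref{P:poles}(a) twice.
\end{proof}

\section{Rings That Are Not Integrally Closed}

In this section, $R \subseteq \tR \subseteq K$ are as in Corollary \ref{C:normal}, and $K$ is transcendental over its prime field.

\subsection{Linear forms cutting out the ring}

Let $p$ be $0$ or a prime. For a ring $B$, let $B^*$ denote $B \otimes \Q$ if $p=0$, and the $p$-adic completion of $B$ otherwise. A \textit{test} consists of
\begin{itemize}
\item such a $p$, equal to $\Char K$ if $\Char K>0$;
\item a transcendence basis $(\bx,\bz)$ of $K$ over its prime field, generating a subring $A \subseteq R$, with $\tR^*$ finite over $A^*$;
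\item an ideal $I = (p^J,\bz)$ of $A^*$ with $J \geq 1$, and an $A$-linear map $\tau \colon \tR \to A^*$.
\end{itemize}
Either of the tuples $\bx,\bz$ may be empty. An element $f \in \tR$ \textit{passes} the test if $\tau(f) \in I$.

\begin{lemma}\label{L:tests}
There are finitely many tests such that $R$ is the set of elements of $\tR$ that pass all of them.
\end{lemma}
\begin{proof}
The $R$-module $\tR/R$ is finitely generated. By primary decomposition, there are an integer $j$ and finitely many primes $\qq$ of $R$ such that
$$R = \tR \cap \bigcap_\qq (R_\qq + \qq^j\tR_\qq).$$
Fix $\qq$, and let $p = \Char R/\qq$. The algebra $R^*/pR^*$ has dimension equal to the transcendence degree of $K$. By Noether normalization \cite[Theorem 13.3]{Eis95}, it is finite over a polynomial ring, over $\Q$ or $\F_p$, in variables $(\bx,\bz')$ such that $\qq$ contracts to $(\bz')$. Choose these variables in $R$, and let $A'$ be the subring that they generate.

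Then $\tR^*$ is finite over $A'^*$, and it is torsion-free. The latter is clear unless $p \neq \Char K$. In that case $\tR/p\tR$ is equidimensional and has no embedded primes, so it is torsion-free over $A'/pA'$. This suffices, since $\tR^*$ is $p$-adically separated and has no $p$-torsion.

Embed $\tR^*$ in a finite free $A'^*$-module $\Omega$, and put $\pp = (p,\bz')$. By the Artin--Rees lemma, $\pp^J\Omega \cap \tR^* \subseteq \pp^j\tR^*$ for some $J \geq 1$. Let $\bz$ consist of the $J$-th powers of the entries of $\bz'$. This determines $A$ and $I$, and $\Omega$ is free over $A^*$.

The total ring of fractions $S$ of $A^*/I$ is a field or $(\Z/p^J)[\bx]_{(p)}$, so it is Artinian and self-injective. Hence the span of $R$ in $\Omega \otimes_{A^*} S$ is the common kernel of finitely many linear forms. Clear their denominators and lift them to maps $\tau \colon \Omega \to A^*$. Every element of $R$ passes the resulting tests. If $f \in \tR$ passes them, then $sf - r \in I\Omega$ for some $r \in R$ and $s \in A-\qq$. Thus $sf-r \in \pp^j\tR^*$, and so $f \in R_\qq+\qq^j\tR_\qq$.
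\end{proof}

We will show that, for each test, the elements failing it form the intersection of $\tR$ with a Diophantine set.

\subsection{A Diophantine cyclic group}

Here $\Char K = 0$, and $k$ is the field of constants of $K$. We use a variant of Denef's construction \cite{Den78}.

\begin{lemma}\label{L:cyclic}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let $y \in K$ be transcendental. After a finite extension of $K$, there are $\gamma_0,\gamma \in E(K)$ with a common nonzero multiple such that $X(\gamma_0)=y$ and $\Z\gamma$ is Diophantine. Moreover, $\gamma$ vanishes at some $k$-rational point $\xi_0$.
\end{lemma}
\begin{proof}
Adjoin $\gamma_0$ and $\sqrt{-1}$, and present $K$ as in Notation \ref{N:setup}. The elements of $E(K\bar k)$ are the morphisms to $E$ from the smooth variety given by $F=0$ and $\partial F/\partial X \neq 0$. Let $\Sigma$ be the Zariski dense set of its geometric points at which $\gamma_0$ is torsion.

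Suppose that a morphism $\gamma'$ is torsion at every point of $\Sigma$. Then $(\gamma_0,\gamma')$ is not dominant, since otherwise its image would contain a pair whose first entry alone is torsion. So the closure of its image is a curve in $E^2$ with infinitely many torsion points. By Raynaud's theorem \cite{Ray83}, such a curve is a torsion translate of an elliptic curve. Hence $\gamma'$ and $\gamma_0$ are linearly dependent over $\Z$.

Fix $\xi_0 \in \Sigma$. The morphisms vanishing at $\xi_0$ form a free abelian group of finite rank, and those that are torsion at a given point form a saturated subgroup. So finitely many points $\xi_1,\dots,\xi_m \in \Sigma$ already cut out a subgroup of rank one. The morphisms vanishing at $\xi_0,\dots,\xi_m$ thus form a cyclic group $\Z\gamma$, which contains a nonzero multiple of $\gamma_0$. Enlarge $k$ so that $\gamma$ and the $\xi_i$ are defined over it. A nonzero $\gamma' \in E(K)$ vanishes at $\xi_i$ if and only if $1/X(\gamma') \in \mm_{\xi_i}$, and also if and only if $1/X(\gamma') \in \mm_{w_{\xi_i}}$. By Lemma \ref{L:spec}(b), this condition is Diophantine.
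\end{proof}

\begin{cor}\label{C:sync}
\hfill
\begin{itemize}
\item[(a)] Every listable subset of $k^m$ has the form $D \cap k^m$, with $D$ Diophantine in $K$.
\item[(b)] Let $W$ be a finite set of prime divisors of residue characteristic $p$, and let $y \in K$ have transcendental residue at each of them. There is a Diophantine set $\cQ$ containing all $y^{p^{2a}}$, $a \geq 0$, with the following property: for each $g \in \cQ$ there is a single $Q$ such that $g \equiv y^Q \pmod{\mm_w}$ for all $w \in W$.
\end{itemize}
\end{cor}
\begin{proof}
Both statements may be proved in a finite extension of $K$.

(a) Put $\zeta = -X/Y$. The functions $\zeta(i\gamma)/\zeta(\gamma)$, for $i \in \Z$, form a Diophantine subset of $\cO_{\xi_0}$, and the $i$-th has value $i$ at $\xi_0$. By DPRM, a listable subset of $k^m$ is defined by polynomial equations over $k$ with unknowns in $\Z$. Let the unknowns range over these functions, and replace each equation by membership in the set $\mm'$ of Lemma \ref{L:spec}(b).

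(b) Choose $E$ with nonintegral $j$-invariant and with good reduction of trace $0$ at $p$. Modulo $p$, the square of Frobenius is then $-p$. At each $w \in W$, the reductions of $\gamma_0$ and $\gamma$ are nonconstant. Let $\cQ$ be the set of $g$ for which there is a nonzero $i\gamma \in \Z\gamma$ such that, for each $w \in W$ and some power $Q_w$ of $p$,
$$g \equiv y^{Q_w}, \qquad X(i\gamma) \equiv X(\gamma)^{Q_w} \pmod{\mm_w}.$$
This is Diophantine by Theorem \ref{T:val} and Lemma \ref{L:frob}. Comparing degrees in the second congruence gives $Q_w = i^2$ for every $w$. For $g = y^{p^{2a}}$, take $i = p^a$.
\end{proof}

\subsection{Tests in characteristic zero}

\begin{prop}\label{P:zero}
For a test with $p=0$, there is a Diophantine set $D$ such that $D \cap \tR = \{f \in \tR \mid \tau(f) \notin I\}$.
\end{prop}
\begin{proof}
Write $\bx = (x_1,\dots,x_n)$ for the whole transcendence basis, and let $Z \subseteq \mathbb A^n$ be the coordinate subspace defined by $I$. We may pass to a finite extension $K'$, replacing $\tau$ by $[K':K]^{-1}\tau \circ \Tr_{K'/K}$. So we use Notation \ref{N:setup}, and assume that $K/k(\bx)$ is Galois.

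Let $\mathcal Y$ be a smooth model of $K$ that is proper over $\mathbb A^n_k$, and let $Z' \subseteq \mathcal Y$ be a subvariety dominating $Z$. Choose a point at which $Z' \to Z$ is smooth, lying above some $\ba_0 \in Z(\Z)$. Enlarge $k$ so that this point is rational.

Write $\tau = \Tr_{k(\bx)/\Q(\bx)} \circ \tau_1$, where $\tau_1(f) = \Tr_{K/k(\bx)}(hf)$ for some $h \in K$. Since $\tR$ contains the ring of integers $\cO_k$, we have $\tau_1(\tR) \subseteq k[\bx]$. For some $M$, the ring $\tR[1/M]$ is finite over $A[1/M]$. So we can choose a prime $\ell$ such that $F$ and all elements of $\tau_1(\tR)$ have coefficients in $\oo = \cO_k \otimes \Z_{(\ell)}$.

Put $\sigma_i = \Tr_{K/k(\bx)}(\theta^i)$. Consider the tuples $(\bc,c_0',\dots,c_{d-1}',\eta)$ over $C$ for which there are $\ba \in Z(\Z)$ and $s \geq 0$ satisfying:
\begin{itemize}
\item[(1)] $F(\bc,X)$ has $d$ distinct roots in $k_v$, for each $v \mid \ell$;
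\item[(2)] $\eta$ and all $c_i-a_i$ lie in $\ell^s\oo$;
\item[(3)] $\Tr_{k/\Q}\bigl(\sum c_i'\sigma_i(\bc)\bigr) \notin \ell^s\Z_{(\ell)}$.
\end{itemize}
By Corollary \ref{C:sync}(a), these tuples form a Diophantine set. Let $D$ be the set of $f$ such that, for one of these tuples,
\begin{itemize}
\item[(4)] $hf \in \sum_{i<d}\bigl(c_i' + \eta\cM_\ff(K) + \sum_j (x_j-c_j)\cB_\bc\bigr)\theta^i$ for each $v \mid \ell$,
\end{itemize}
where $\ff$ and $\cB_\bc$ are those attached to $v$.

Let $f \in \tR$, and assume (1), (2) and (4). Fix $v \mid \ell$. By Lemma \ref{L:spec}(a), we have $(hf)(\xi) \equiv \sum c_i'\vartheta^i \pmod{\ell^s}$ at each of the $d$ points $\xi = (\bc,\vartheta)$. Also $\tau_1(f) = \sum_\xi \iota_\xi(hf)$. Summing over $\xi$ and letting $v$ vary, we get
\begin{equation}\label{E:cong}
\tau_1(f)(\ba) \equiv \tau_1(f)(\bc) \equiv \sum c_i'\sigma_i(\bc) \pmod{\ell^s\oo}.
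\end{equation}
So (3) implies that $\tau(f)(\ba) \neq 0$, and hence that $\tau(f) \notin I$.

Conversely, suppose that $\tau(f) \notin I$. Every $\ba \in Z(\Z)$ that is $\ell$-adically close to $\ba_0$ lifts to $\mathcal Y(k_v)$ for all $v \mid \ell$. Choose such an $\ba$, and an $s$, with $\tau(f)(\ba) \notin \ell^s\Z_{(\ell)}$. Write $hf = \sum f_i\theta^i$ with $f_i \in k(\bx)$. Since $\mathcal Y$ is smooth, each lift of $\ba$ is a limit of $k_v$-points at which the conjugates of $\theta$ are regular and take distinct values. Condition (1) is open. So by density there is $\bc \in C^n$ satisfying (1) and $\bc \equiv \ba \pmod{\ell^s}$, at which all $f_i$ are regular. Choose a nonzero $\eta \in C \cap \ell^s\oo$, and then choose $c_i' \in C$ so close to $f_i(\bc)$ that (4) holds. Now \eqref{E:cong} gives (3).
\end{proof}

\subsection{Tests modulo a power of a prime}

Fix a test with $p>0$ that some element fails. We first factor it through an Artinian ring.

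\begin{lemma}\label{L:artin}
There are an integer $j \geq 1$, a tuple $\by = (y_1,\dots,y_r)$ in $K$, and a finite set $W$ of valuations on $K$ with the following properties.
\begin{itemize}
\item[(a)] Either $W$ consists of prime divisors of residue characteristic $p$, or $\Char K = p$ and $W$ consists of the trivial valuation. The ring $\cO_W = \bigcap_{w \in W}\cO_w$ contains $\tR$.
\item[(b)] There is an Artinian quotient $\Lambda$ of $\cO_W$, with residue fields the $\kappa_w$, whose local factors are finite and free over $\Lambda_0 = (\Z/p^j)[\by]_{(p)}$.
\item[(c)] There is a $\Lambda_0$-linear map $\bar\tau \colon \Lambda \to \Lambda_0$ such that, for $f \in \tR$, the element $\bar\tau(f)$ is a polynomial in $\by$, and it is zero if and only if $\tau(f) \in I$.
\end{itemize}
\end{lemma}
\begin{proof}
If $\Char K = p$ and $\bz$ is empty, take $\Lambda = K$, $\by = \bx$ and $j=1$. Otherwise put
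\begin{align*}
\varpi &= p^J, & \by &= (\bx,\bz/\varpi), & V &= \Z[\by]_{(p)} && \text{if } \Char K = 0,\\
\varpi &= z_1, & \by &= (\bx,z_2/\varpi,z_3/\varpi,\dots), & V &= \F_p[\varpi,\by]_{(\varpi)} && \text{if } \Char K = p.
\end{align*}
Then $A^*$ maps to the completion $\widehat V$, and $A^*/I$ embeds in $V/\varpi V$ as the polynomials in $\bx$. Let $\tR V$ be the subring of $K$ generated by $\tR$ and $V$. The kernel of $\tR \otimes_A V \to \tR V$ is torsion, so $\tau$ extends to a $V$-linear map $\tR V \to \widehat V$.

The normalization of $\tR V$ is $\cO_W$, for some set $W$ of extensions of the valuation of $V$. It is finite over $\tR V$, so $\varpi^a\cO_W \subseteq \tR V$ for some $a$. The map $g \mapsto \tau(\varpi^ag)$ induces
$$\Lambda := \cO_W/\varpi^{a+1}\cO_W \to V/\varpi^{a+1}V,$$
and this sends $f \in \tR$ to $\varpi^a\tau(f)$. In characteristic $0$, this map is $\bar\tau$, with $j = (a+1)J$. In characteristic $p$, take its coefficient of $\varpi^a$, and $j=1$.
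\end{proof}

If $r=0$, then $\Lambda$ is finite, and all its subsets have Diophantine preimages by Theorem \ref{T:val}. So assume that $r \geq 1$.

For each $w \in W$, take the minimal polynomial of a generator of the separable closure of $\F_p(\by)$ in $\kappa_w$. Choose $\F_q$ and a point of $\F_q^r$ at which each of these polynomials is defined and splits into distinct linear factors. Let $\oo$ be the ring of Witt vectors of length $j$ over $\F_q$. Lift the point to $\ba \in \oo^r$, and put $t_i = y_i-a_i$. From now on we tensor $\Lambda$, $\Lambda_0$ and $\bar\tau$ with $\oo$, so that
$$\Lambda_0 = \oo[\bt]_{(p)} \subseteq \mathcal L := \oo((t_1))\cdots((t_r)).$$
Let $\lambda_0 \colon \mathcal L \to \Z/p^j$ send a series to the trace of its constant term.

The elements of $\Lambda$ are represented by tuples from $\cO_W$. We call a relation on $\Lambda$ Diophantine if its preimage is Diophantine in $K$. By Theorem \ref{T:val}, equality and the ring operations are Diophantine. So are the local factors of $\Lambda$ and their maximal ideals, which are finitely generated ideals. Hence so are the preimages of the Diophantine sets over the residue fields.

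\begin{lemma}\label{L:functional}
The fibres of $\lambda = \lambda_0 \circ \bar\tau \colon \Lambda \to \Z/p^j$ are Diophantine.
\end{lemma}
\begin{proof}
We may treat one local factor $\Lambda_1$ at a time. Let $\kappa$ be its residue field, and let $\kappa'$ be the separable closure of $\F_q(\bt)$ in $\kappa$. By Hensel's lemma, $\Lambda_1$ contains a finite \'etale $\Lambda_0$-algebra $\Lambda'$ with $\Lambda'/p\Lambda' = \kappa'$.

For large $s$ and any $g \in \Lambda_1$, the power $g^{p^s}$ depends only on the residue of $g$, and lies in $\Lambda'$. Since $\bt$ is a $p$-basis of $\kappa'$, every element of $\Lambda'$ has the form
\begin{equation}\label{E:digits}
\sum_{0 \leq i<j}\ \sum_{\nu \in [0,p^s)^r} p^i\,\bt^\nu g_{i,\nu}^{p^s}, \qquad g_{i,\nu} \in \Lambda'.
\end{equation}
Allowing $g_{i,\nu} \in \Lambda_1$ gives the same set, so $\Lambda'$ is Diophantine.

Let $\Fr$ be the endomorphism of $\Lambda_0$ and of $\mathcal L$ that acts by Frobenius on $\oo$ and sends $t_i$ to $t_i^p$. It extends uniquely to a lift of Frobenius on $\Lambda'$. This lift has a Diophantine graph, since it replaces $\bt^\nu g^{p^s}$ by $\bt^{p\nu}g^{p^{s+1}}$ in \eqref{E:digits}.

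As $\Lambda'$ is \'etale, $\bar\tau|_{\Lambda_1} = \Tr_{\Lambda'/\Lambda_0} \circ \tau'$ for some $\Lambda'$-linear map $\tau' \colon \Lambda_1 \to \Lambda'$. The graph of $\tau'$ is a finitely generated $\Lambda'$-module, so it is Diophantine. By the choice of $\ba$, the trace is the sum of the $\Lambda_0$-embeddings $\sigma \colon \Lambda' \to \mathcal L$. These commute with $\Fr$, because they do so modulo $p$. It remains to show that each $\ker(\lambda_0\sigma)$ is Diophantine.

The reduction of $\sigma$ induces a valuation of rank $r$ on $\kappa'$. It comes from regular parameters at a smooth point, so it is a composite of prime divisors. Its maximal ideal $\mm_\sigma$ is Diophantine by Theorem \ref{T:val} and (D3). Let $\cN$ be the Diophantine set of all
$$\Fr(g_0) - g_0 + \sum_{0 \neq \nu \in [0,p)^r}\bt^\nu\Fr(g_\nu) + m^{p^j}, \qquad g_\nu, m \in \Lambda',\quad \bar m \in \mm_\sigma.$$
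The series $\sigma(m)$ is congruent modulo $p$ to a series with only lexicographically positive exponents, and the two have the same $p^j$-th power. It follows that $\lambda_0\sigma$ vanishes on $\cN$.

The image $\overline\cN$ of $\cN$ in $\kappa'$ is an additive group containing $\mm_\sigma$ and the elements of $\F_q$ of trace zero. For $g = \sum_{\nu \in [0,p)^r} \bt^\nu g_\nu^p \in \kappa'$, put $\psi(g) = g_0$; this is the Cartier operator. Then $g-\psi(g) \in \overline\cN$. On series, $\psi$ acts by $\sum c_\nu\bt^\nu \mapsto \sum c_{p\nu}^{1/p}\bt^\nu$. In a given series the exponent of $t_r$ is bounded below. Among the terms where it is zero, the exponent of $t_{r-1}$ is bounded below, and so on. Hence $\psi^i(g) \in \F_q+\mm_\sigma$ for large $i$. Therefore $\overline\cN$ is the whole kernel of $\lambda_0\sigma$ modulo $p$. Successive approximation now gives
$$\ker(\lambda_0\sigma) = \cN + p\cN + \dots + p^{j-1}\cN. \qedhere$$
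\end{proof}

\begin{prop}\label{P:p}
For a test with $p>0$, there is a Diophantine set $D$ such that $D \cap \tR = \{f \in \tR \mid \tau(f) \notin I\}$.
\end{prop}
\begin{proof}
We keep the assumptions and notation above. Choose $s$ as in the last proof, valid for all local factors, and put $\mu = (q-1)p^s$. Let $\cQ$ be the set of Corollary \ref{C:sync}(b) for $y = y_1$ if $\Char K = 0$, and the set of all $y_1^Q$ otherwise. Each element of $\cQ$ specifies one exponent $Q$, common to all the residue fields of $\Lambda$.

Take elements of $\cQ$ specifying $Q>1$ and $Q_1,\dots,Q_r$. In each field $\kappa'$, Lemma \ref{L:frob} lets us define $t_i^{Q-1}$ and ask for an element $\eta_i$ with $\eta_i^{Q-1} = t_i^{Q_i-1}$. Taking valuations, we see that $\eta_i$ exists exactly when $m_i = (Q_i-1)/(Q-1)$ is an integer, and then $\eta_i \in \F_q^\times t_i^{m_i}$. The $\mu$-th powers of any lifts of $\eta_i$ and of $t_i^{Q-1}$ to the local factor are exactly $t_i^{\mu m_i}$ and $t_i^{\mu(Q-1)}$. The exponents are the same in all local factors. So we obtain a Diophantine subset $\mathcal H$ of $\Lambda$, contained in $\Lambda_0$, consisting of elements
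$$h = c\,\bt^{-\nu}\prod_{i=1}^r \frac{t_i^{-\mu m_i}}{1-t_i^{\mu(Q-1)}}, \qquad c \in \oo,\quad \nu \in [0,\mu)^r.$$
It contains all such elements for which $Q>1$ is a power of $p^2$ and the $Q_i$ are powers of $Q$.

Let $D$ be the set of $f \in \cO_W$ such that $\lambda(hf) \neq 0$ for some $h \in \mathcal H$. It is Diophantine by Lemma \ref{L:functional}. Let $f \in \tR$, and put $\delta = \bar\tau(f) \in \oo[\bt]$. Then $\lambda(hf) = \lambda_0(h\delta)$, so $f \notin D$ if $\delta = 0$.

Suppose that $\delta$ has a nonzero coefficient $\delta_0$, at the exponent $\nu+\mu(n_1,\dots,n_r)$ with $\nu \in [0,\mu)^r$. Take a power $Q$ of $p^2$ with $Q-1>\deg\delta$, and put $Q_i = Q^{n_i}$. Then $m_i \geq n_i$ and $m_i \equiv n_i \pmod{Q-1}$. The constant term of $h\delta$ is $c$ times the sum of the coefficients of $\delta$ at the exponents $\nu+\mu(n_1',\dots,n_r')$ with $n_i' \leq m_i$ and $n_i' \equiv m_i \pmod{Q-1}$. By the choice of $Q$, this constant term is $c\delta_0$. It has nonzero trace for a suitable $c$, so $f \in D$.
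\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
There is nothing to prove if $K$ is finite. If $K$ is a number field, then $K-R$ is listable, and so it is Diophantine by \cite{BB26}; for $K = \Frac R$ this was already shown in \cite{Daa21}. So assume that $K$ is transcendental over its prime field.

Let $s_1,\dots,s_m$ be a transcendence basis of $K$ over $\Frac R$. Then
$$R = R[s_1,\dots,s_m] \cap R[s_1^{-1},\dots,s_m^{-1}].$$
It suffices to treat the two rings on the right, so we may assume that $K$ is finite over $\Frac R$.

By Corollary \ref{C:normal}, the set $K-\tR$ is Diophantine. Take the tests of Lemma \ref{L:tests}, and let $D_1,\dots,D_l$ be the Diophantine sets attached to them by Propositions \ref{P:zero} and \ref{P:p}. Then
$$K-R = (K-\tR) \cup D_1 \cup \dots \cup D_l,$$
which is Diophantine. Since $K$ is not algebraically closed, the defining formula can be written with a single polynomial equation.
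\end{proof}

The formula depends on $R$ and $K$, and we have not tried to bound its number of quantifiers. The proof does not decide whether $R$ itself is Diophantine in $K$.

\end{document}
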